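\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,mathtools,enumitem,hyperref}
\setlist[enumerate,1]{label=\textup{(\alph*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{theorem}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
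\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Eff}{\overline{Eff}}
\DeclareMathOperator{\NE}{\overline{NE}}

\begin{document}

\title{A projective Kunz theorem and complete flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

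\begin{abstract}
We prove that a proper variety in positive characteristic carries an invertible sheaf with globally free Frobenius pushforward if and only if it is a complete flag variety $G/B$. This is a projective form of Kunz's theorem and a converse to the Andersen--Haboush theorem. It holds in all dimensions and characteristics. As a corollary, complete flag varieties are the equality case of a sharp bound for the separation of Frobenius jets.
\end{abstract}

\maketitle

\section{Introduction}

In characteristic $p>0$, every variety $X$ comes with its Frobenius endomorphism $F\colon X\to X$, and this single map records a great deal of local geometry. The basic example is Kunz's theorem \cite{Kunz}: $X$ is smooth precisely when $F_*\sO_X$ is locally free. One would like to know what the global counterpart of this statement is. The most naive guess fails, since on a projective variety of positive dimension $F_*\sO_X$ has too few sections to be free.

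Two substitutes for freeness have been studied. The first is to split as a direct sum of invertible sheaves. By work of Thomsen and Achinger \cite{Thomsen,Achinger}, smooth projective toric varieties are those on which the Frobenius pushforward of every invertible sheaf splits in this way. Sannai and Tanaka \cite{ST} characterized ordinary abelian varieties along similar lines.

The second substitute is positivity. Looking for a projective analog of Kunz's theorem, Carvajal-Rojas and Patakfalvi \cite{CRP} proposed to study the Frobenius-trace kernel
\[
\sE_{X,e}\coloneqq (F^e_*\sO_X/\sO_X)^{\vee}.
\]
Carvajal-Rojas and \"Ozavc{\i} \cite{CRO} described its positivity on toric varieties. In particular, they gave Frobenius-theoretic characterizations of projective spaces and of homogeneous spaces among smooth toric varieties. Beyond the toric case, no classification is known. Ampleness of $\sE_{X,e}$ is a strong restriction \cite{Mallory,CO}, but it is shared by projective spaces, most quadrics, and most Grassmannians of classical type \cite{CO}.

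In this article, we keep the word ``free'' and change the sheaf instead. Locally, nothing distinguishes $\sO_X$ from another invertible sheaf, so the following is the literal global reading of Kunz's condition. Throughout, $q\coloneqq p^e$.

\begin{question}\label{que.Main}
Which projective varieties $X$ carry an invertible sheaf $\sL$ such that $F^e_*\sL$ is a free $\sO_X$-module?
\end{question}

The projective line is an example, with $\sL=\sO(q-1)$. More generally, let $X=G/B$ be the \emph{complete flag variety} of a semisimple group $G$, where $B$ is a Borel subgroup. Let $\Theta$ be the unique invertible sheaf on $X$ with $\Theta^2\simeq\omega_X^{-1}$. Andersen and Haboush \cite{Andersen,Haboush} proved that $F^e_*\Theta^{q-1}$ is free, its space of sections being the Steinberg module; see \cite{Samokhin} for this formulation. This identity is the source of their proof of Kempf's vanishing theorem. Our main result says that there are no other examples.

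\begin{theoremA}[Theorem \ref{thm.Main}]
Let $X$ be a proper variety over an algebraically closed field of characteristic $p>0$. The following statements are equivalent:
\begin{enumerate}
\item $F^e_*\sL$ is free for some $e>0$ and some invertible sheaf $\sL$.
\item For every $e>0$, there is an invertible sheaf $\sL$ such that $F^e_*\sL$ is free.
\item $X$ is a complete flag variety.
\end{enumerate}
In that case, $F^e_*\sL$ is free if and only if $\sL\simeq\Theta^{q-1}$.
\end{theoremA}

The content of Theorem A is the implication (a)$\Rightarrow$(c). Note that no group is given in (a), and that nothing is assumed about $p$, the dimension, or the singularities of $X$. The semisimple group has to be produced from the Frobenius map. To our knowledge, no such converse to the Andersen--Haboush theorem was known.

The condition in Theorem A can be tested at one point. Following Musta\c{t}\u{a} and Schwede \cite{MS}, we say that $\sL$ \emph{separates $q$-Frobenius jets} at $x$ if $H^0(X,\sL)\to\sL/\fm_x^{[q]}\sL$ is surjective.

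\begin{theoremB}[Corollary \ref{cor.Jets}]
Let $X$ be a smooth projective variety and let $\sL=\sO_X(L)$ separate $q$-Frobenius jets at some point. Then $2L+(q-1)K_X$ is $\bQ$-linearly equivalent to an effective $\bQ$-divisor. It is numerically trivial if and only if $X$ is a complete flag variety and $\sL\simeq\Theta^{q-1}$.
\end{theoremB}

The first assertion is elementary, and it bounds the Frobenius--Seshadri constant of the anticanonical sheaf of a Fano variety by $2$. The point of Theorem B is the equality case.

Part of our argument works in any rank. It yields a strengthening of the nefness of $\sE_{X,1}$ that holds on every rational homogeneous space $G/P$ (with $P$ reduced).

\begin{theoremC}[Proposition \ref{prop.Basic}, Corollary \ref{cor.FreeCurves}, Remark \ref{rem.Homogeneous}]
Let $X$ be a proper variety with a locally free sheaf $\sV\neq0$ such that $F_*\sV$ is free. Then $X$ is a smooth $F$-split Fano variety and $\sE_{X,1}$ is globally generated. Moreover, the non-free rational curves have codimension at least $2$ in every component of the space of rational curves on $X$, and $\Nef(X)=\Eff(X)$.
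\end{theoremC}

Let us outline the proof of Theorem A. In Section \ref{sec.Basic}, we see that $X$ is an $F$-split Fano variety with Todd class $\exp(-K_X/2)$. In Section \ref{sec.Freeness}, we restrict $\sL$ to Frobenius neighborhoods inside families of rational curves and obtain Theorem C. This rules out both inseparable covering families and families that do not cover $X$. In Section \ref{sec.Lifts}, we lift $X$ to characteristic zero using a vanishing theorem of Petrov \cite{Petrov}. There, every extremal ray forces a zero of the anticanonical Hilbert polynomial. Since this polynomial has only one root, every extremal contraction turns out to be a smooth $\bP^1$-fibration. The lift is then a complete flag variety by the theorem of Occhetta, Sol\'a Conde, Watanabe, and Wi\'sniewski \cite{OSWW}. In Section \ref{sec.Homogeneity}, we return to characteristic $p$. We attach a Frobenius splitting to a general pair of points and use it to show that $X$ is homogeneous with reduced stabilizers.

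The recognition theorem of \cite{OSWW} has a characteristic-free version due to Grojnowski and Shepherd-Barron \cite{GSB}, which starts from $\bP^1$-fibrations on $X$ itself. A numerical version over $\mathbb{C}$ was given by Watanabe \cite{Watanabe}. We use neither.

\begin{convention}
We work over an algebraically closed field $k$ of characteristic $p>0$, except where characteristic zero is specified. Varieties are integral and points are closed. The letter $X$ denotes a proper variety of dimension $d\geq1$, and $F$ is its absolute Frobenius. A sheaf is \emph{free} if it is globally isomorphic to $\sO_X^{\oplus N}$. Fano varieties are smooth, and $\rho(X)$ is the Picard rank. Results proved over $\mathbb{C}$ are used over any algebraically closed field of characteristic zero.
\end{convention}

\section{Preliminaries on Rational Curves and Fano Varieties}

We collect here the results on which our proofs rely.

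\subsection{Rational curves}
Let $Y$ be a smooth projective $d$-dimensional variety over an algebraically closed field. The \emph{degree} of a non-constant map $f\colon\bP^1\to Y$ is $\delta\coloneqq\deg f^*\sT_Y$, and $f$ is \emph{free} if $f^*\sT_Y$ is globally generated. The following facts are in \cite[II.1--II.3, III.1]{KollarBook}.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} The tangent space of $\Hom(\bP^1,Y)$ at $f$ is $H^0(f^*\sT_Y)$, and every component through $f$ has dimension at least $\delta+d$. If $f$ is free, then $\Hom(\bP^1,Y)$ is smooth of dimension $\delta+d$ at $f$ and the evaluation map is smooth along $\bP^1\times\{f\}$.
\item\label{R2} Freeness is an open condition, also in smooth families of varieties. A free map lifts to every smooth projective lift of $Y$ over a complete discrete valuation ring.
\item\label{R3} A \emph{family of rational curves} is an irreducible component $\cH$ of the normalized space of rational curves on $Y$. It is the quotient by $\Aut(\bP^1)$ of a component of the normalized space of maps that are birational onto their images. It comes with a smooth $\bP^1$-fibration $\pi\colon\cU\to\cH$ and a map $\ev\colon\cU\to Y$. We call $\cH$ \emph{unsplit} if its members do not degenerate to reducible or non-reduced cycles. In that case, $\cH$ is projective.
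\item\label{R4} In characteristic zero, the non-free members of $\cH$ do not dominate $Y$.
\item\label{R5} If $Y$ is Fano, then $\NE(Y)$ is generated by finitely many rational curves.
\end{enumerate}

The next formula is a consequence of Grothendieck--Riemann--Roch.

\begin{theorem}[{Araujo--Castravet \cite[Proposition 1.3]{AC}}]\label{thm.AC}
In characteristic zero, let $\cH$ be an unsplit family containing a free curve of degree $\delta$. Let $S$ be a connected component of a general fiber of $\ev\colon\cU\to Y$. Let $\pi_S$ and $\ev_S$ be the maps from $\cU\times_{\cH}S$ to $S$ and to $Y$. Then $S$ is a smooth projective variety of dimension $\delta-2$, and there is an ample class $\lambda$ on $S$ such that
\[
-K_S\equiv\pi_{S*}\ev_S^*\ch_2(\sT_Y)+\tfrac{\delta-2}{2}\,\lambda .
\]
\end{theorem}

\subsection{Vanishing and recognition theorems}

\begin{theorem}[{Petrov \cite[Theorem 1.1]{Petrov}}]\label{thm.Petrov}
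Let $X$ be smooth, projective and $F$-split, and let $\mathscr{A}$ be an ample invertible sheaf. Then $H^i(X,\Omega^j_X\otimes\mathscr{A})=0$ for $i+j>d$.
\end{theorem}

Taking $j=d$ and $j=d-1$ gives the following.

\begin{corollary}\label{cor.Vanishing}
Let $X$ be an $F$-split Fano variety. Then nef invertible sheaves on $X$ have no higher cohomology, and $H^2(X,\sT_X)=0$.
\end{corollary}

\begin{theorem}[{Koll\'ar \cite[Theorem 7.1]{KollarImages}}]\label{thm.Kollar}
Let $g\colon U\to Y$ be a surjective morphism of smooth projective varieties in characteristic zero. If a general fiber $S$ is connected and $H^i(S,\sO_S)=0$ for all $i>0$, then $Rg_*\sO_U=\sO_Y$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{OSWW}, \cite{Demazure}}]\label{thm.OSWW}
In characteristic zero, a Fano variety $Y$ all of whose extremal contractions are smooth $\bP^1$-fibrations is a complete flag variety. In that case, $\Aut^0(Y)$ is semisimple of rank $\rho(Y)$ and of dimension $2\dim Y+\rho(Y)$.
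\end{theorem}

\section{Basic Geometry of Free Frobenius Pushforwards}\label{sec.Basic}

Let $\sV$ be a locally free sheaf on $X$. The fiber of $F^e_*\sV$ at $x$ is $\sV/\fm_x^{[q]}\sV$. A locally free sheaf on a proper variety is free exactly when its global sections map bijectively onto every fiber. This gives the following criterion.

\begin{lemma}\label{lem.Jets}
If $X$ is smooth, then $F^e_*\sV$ is free if and only if $H^0(X,\sV)\to\sV/\fm_x^{[q]}\sV$ is bijective for all $x\in X$.
\end{lemma}

For $X$ smooth, we set $\vartheta\coloneqq-K_X/2\in\CH^1(X)_{\bQ}$.

\begin{proposition}\label{prop.Basic}
Suppose that $\sV$ has rank $m>0$ and that $F^e_*\sV$ is free. Then:
\begin{enumerate}
\item $X$ is an $F$-split Fano variety and $c_1(\sV)=m(q-1)\vartheta$.
\item $\sE_{X,e}$ is globally generated.
\item If $m=1$, then $\td(X)=\exp(\vartheta)$ and $\ch_2(\sT_X)=0$ in $\CH^*(X)_{\bQ}$. In particular, $\vartheta^d=d!$ and, for every divisor $D$,
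\begin{equation}\label{eq.Hilbert}
\chi(X,\sO_X(D))=(D+\vartheta)^d/d!.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Locally, $F^e_*\sO_X$ is a direct summand of $F^e_*\sV$. Hence $X$ is smooth by Kunz's theorem. By Lemma \ref{lem.Jets}, the global sections of $\sV$ generate $\sV/\fm_x^2\sV$ for every $x$. They therefore define an unramified, hence finite, morphism to a Grassmannian. Thus $\det\sV$ is ample and $X$ is projective.

The map $F^e_*$ acts on $\CH^j(X)_{\bQ}$ as multiplication by $q^{d-j}$. Grothendieck--Riemann--Roch \cite[\S15.2]{Fulton}, applied to the relative Frobenius, then gives
\begin{equation}\label{eq.GRR}
\big(\ch(F^e_*\sW)\td(X)\big)_j=q^{d-j}\big(\ch(\sW)\td(X)\big)_j
\end{equation}
for every locally free sheaf $\sW$. For $j=1$, this reads
\begin{equation}\label{eq.c1}
c_1(F^e_*\sW)=q^{d-1}\big(c_1(\sW)-(\operatorname{rk}\sW)(q-1)\vartheta\big).
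\end{equation}
Hence $c_1(\sV)=m(q-1)\vartheta$, and so $X$ is Fano.

A nonzero $s\in H^0(X,\sV)$ defines a composition $\sO_X\to F^e_*\sO_X\to F^e_*\sV$ with $1\mapsto s$. This is a nonzero section of a free sheaf on a proper variety, so it splits. Thus $X$ is $F$-split, proving (a).

Letting $s$ run through a basis of $H^0(X,\sV)$, we obtain a map from $F^e_*\sO_X$ to a free sheaf. It is injective on every fiber, because $\sV/\fm_x^{[q]}\sV$ is a faithful $\sO_X/\fm_x^{[q]}$-module spanned by global sections. So $(F^e_*\sO_X)^\vee$ is globally generated, and so is its direct summand $\sE_{X,e}$. This proves (b).

For (c), let $\psi$ be the ring automorphism of $\CH^*(X)_{\bQ}$ that multiplies $\CH^j$ by $q^j$. Then \eqref{eq.GRR} says that
\[
\psi(\td(X))=\exp(c_1(\sV))\td(X).
\]
Write $\log\td(X)=\sum_j t_j$ with $t_j\in\CH^j(X)_{\bQ}$. Taking logarithms gives $(q^j-1)t_j=0$ for $j\geq2$. Since $t_1=\vartheta$ and $t_2=-\ch_2(\sT_X)/12$, the first two assertions follow. Hirzebruch--Riemann--Roch gives \eqref{eq.Hilbert}. Finally, $\vartheta^d/d!=\chi(\sO_X)=1$ by Corollary \ref{cor.Vanishing}.
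\end{proof}

In rank $1$, we may always pass to the first Frobenius.

\begin{lemma}\label{lem.FirstFrobenius}
If $F^e_*\sL$ is free for an invertible sheaf $\sL$ and some $e>0$, then $F_*\sM$ is free for some invertible sheaf $\sM$.
\end{lemma}

\begin{proof}
Set $\sM\coloneqq\omega_X^{(1-p)/2}$ if $p$ is odd and $\sM\coloneqq\sL\otimes\omega_X^{(q-2)/2}$ if $p=2$. Set $\sN\coloneqq\sL\otimes\sM^{-q/p}$. Then $c_1(\sM)=(p-1)\vartheta$ and $c_1(\sN)=(q/p-1)\vartheta$, so both sheaves are nef. By Corollary \ref{cor.Vanishing} and \eqref{eq.Hilbert}, we have $h^0(\sM)=p^d$ and $h^0(\sN)=(q/p)^d$. Pick $0\neq t\in H^0(X,\sN)$.

Suppose that a nonzero $s\in H^0(X,\sM)$ lies in $\fm_x^{[p]}\sM$. Then $s^{q/p}t$ is a nonzero section of $\sL$ lying in $\fm_x^{[q]}\sL$, contradicting Lemma \ref{lem.Jets}. Hence $H^0(X,\sM)\to\sM/\fm_x^{[p]}\sM$ is injective for all $x$. Both sides have dimension $p^d$, so Lemma \ref{lem.Jets} applies.
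\end{proof}

\section{On the Freeness of Rational Curves}\label{sec.Freeness}

In this section, $\sV$ is a locally free sheaf of rank $m>0$ such that $F_*\sV$ is free. In particular, $X$ is Fano.

For a locally free sheaf $\sW$, let $\mathsf{T}(\sW)$ be the quotient of $\operatorname{Sym}\sW$ by the ideal generated by the $p$-th powers of the sections of $\sW$. If $\sW$ has rank $r$ on $\bP^1$, splitting it into invertible sheaves shows that
\[
\operatorname{rk}\mathsf{T}(\sW)=p^r,\qquad \deg\mathsf{T}(\sW)=\tfrac{1}{2}p^r(p-1)\deg\sW .
\]
These truncated symmetric algebras are the graded pieces of Frobenius neighborhoods. They were used in this way in \cite{Sun}, and along subschemes in \cite{Mallory}. We use them in the directions in which a curve moves. This requires no separability assumption on the family.

\begin{proposition}\label{prop.Freeness}
Let $H\subset\Hom(\bP^1,X)$ be a locally closed subvariety parametrizing non-constant maps of degree $\delta$. If $\dim H\geq\delta+d-1$, then a general member of $H$ is free.
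\end{proposition}

\begin{proof}
We may assume that $H$ is smooth. Let $\phi\colon\bP^1\times H\to X$ be the evaluation map. Let $r$ be the maximal rank of the differential of $\phi$ in the direction of $H$. Let $h\in H$ be general, with corresponding map $f\colon\bP^1\to X$. Then the image $\sF$ of
\[
\theta\colon T_hH\otimes\sO_{\bP^1}\to f^*\sT_X
\]
is a globally generated locally free sheaf of rank $r$. By \ref{R1}, $T_hH$ injects into $H^0(\sF)$. Therefore,
\begin{equation}\label{eq.Dimension}
\delta+d-1\leq\dim H\leq\deg\sF+r .
\end{equation}

\begin{claim}\label{claim.Degree}
We have $\deg\sF\leq\delta$. If equality holds, then $\sF$ is a subbundle of $f^*\sT_X$.
\end{claim}

\begin{proof}[Proof of claim]
Let $\Lambda\coloneqq\sO_{H,h}/\fm_h^{[p]}$, with maximal ideal $\fn$. Let $Z\coloneqq\bP^1\times\Spec\Lambda$ and $g\coloneqq\phi|_Z$. We regard sheaves on $Z$ as $\sO_{\bP^1}$-modules. The $p$-th power of any function on $Z$ lies in $\sO_{\bP^1}$, and $g^*a^p=f^*a^p$ for every local function $a$ on $X$.

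Let $\sB\subset\sO_Z$ be the $\sO_{\bP^1}$-span of the functions $g^*a$. It is a coherent subalgebra. If $a_1,\dots,a_d$ are local coordinates at $f(t)$, then $\sB$ is generated near $t\in\bP^1$ by the elements
\[
\partial a_i\coloneqq g^*a_i-f^*a_i\in\fn\sO_Z,
\]
whose $p$-th powers vanish.

We first show that $\operatorname{rk}\sB\leq p^r$. Choose $t$ such that $\theta$ has rank $r$ at $t$, and let $u$ be a coordinate on $\bP^1$ at $t$. After relabeling the $a_i$, the functions $u$ and $y_i\coloneqq\phi^*a_i$ for $i\leq r$ extend to local coordinates $u,y_1,\dots,y_n$ on $\bP^1\times H$ at $(t,h)$. The vector fields $\partial/\partial y_j$ span the direction of $H$, in which the differential of $\phi$ has rank at most $r$. Hence $\partial(\phi^*a)/\partial y_j=0$ for all $a$ and all $j>r$. The coordinates form a $p$-basis, so $\phi^*a$ is a polynomial in $u,y_1,\dots,y_r$ whose coefficients are $p$-th powers. Restricting to $Z$, we see that $\partial a_1,\dots,\partial a_r$ generate $\sB$ near $t$. Thus $\operatorname{rk}\sB\leq p^r$.

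Next, filter $\sB$ by the subsheaves $\sB\cap\fn^j\sO_Z$. Then
\[
\gr\sB\subset\gr\sO_Z=\mathsf{T}(T_h^\vee H\otimes\sO_{\bP^1})
\]
is a graded subalgebra, and $\gr^1\sB$ is the image of $\theta^\vee$. This map factors as
\[
f^*\Omega^1_X\to\sF^\vee\hookrightarrow T_h^\vee H\otimes\sO_{\bP^1}.
\]
The second arrow is the inclusion of a subbundle. The first is generically surjective, and it is surjective exactly when $\sF$ is a subbundle of $f^*\sT_X$. So $\gr\sB$ generically contains the subbundle $\mathsf{T}(\sF^\vee)$, which has rank $p^r$. By the bound on the rank of $\sB$, the two agree generically. We conclude that $\gr\sB\subset\mathsf{T}(\sF^\vee)$, with a cokernel $\sQ$ of finite length.

Now let $\sW\subset g^*\sV$ be the $\sO_{\bP^1}$-span of the pullbacks of the local sections of $\sV$. Since $F_*\sV$ is free, every local section of $\sV$ has the form $\sum b_i^ps_i$ with $s_i\in H^0(X,\sV)$. Its pullback is $\sum(f^*b_i)^pg^*s_i$. Hence $\sW$ is a globally generated $\sO_{\bP^1}$-module.

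On the other hand, a local trivialization of $\sV$ identifies $\sW\subset g^*\sV$ with $\sB^{\oplus m}\subset\sO_Z^{\oplus m}$. Modulo $\fn$, the transition matrices are those of $f^*\sV$. The induced filtration on $\sW$ therefore has $\gr\sW\simeq f^*\sV\otimes\gr\sB$. By Proposition \ref{prop.Basic}, $\deg f^*\sV=m(p-1)\delta/2$. Thus
\[
0\leq\deg\sW=p^r\deg f^*\sV+m\deg\gr\sB=\tfrac12mp^r(p-1)(\delta-\deg\sF)-m\length\sQ .
\]
This gives $\deg\sF\leq\delta$. If equality holds, then $\sQ=0$ and so $\gr^1\sB=\sF^\vee$; as required.
\end{proof}

If $r=d$, then $f^*\sT_X$ is generically generated by global sections, so $f$ is free. If $r<d$, then \eqref{eq.Dimension} and Claim \ref{claim.Degree} force $r=d-1$ and $\deg\sF=\delta$. Moreover, $\sF$ is then a subbundle. So $f^*\sT_X$ is an extension of $\sO_{\bP^1}$ by $\sF$, and $f$ is again free.
\end{proof}

\begin{corollary}\label{cor.FreeCurves}
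With notation as above, the following statements hold:
\begin{enumerate}
\item The locus of non-free maps of degree $\delta>0$ in $\Hom(\bP^1,X)$ has dimension at most $\delta+d-2$.
\item Every non-constant map $\bP^1\to X$ deforms to a free one.
\item $\Nef(X)=\Eff(X)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply Proposition \ref{prop.Freeness} to the reduced components of this locus. Then (b) follows from \ref{R1}. By (b) and \ref{R5}, the Mori cone is generated by free curves. Effective divisors have non-negative degree on free curves, which gives (c).
\end{proof}

\begin{remark}\label{rem.Homogeneous}
Every $G/P$ with $P$ reduced carries such a sheaf $\sV$. Indeed, let $\varpi\colon G/B\to G/P$ be the projection and set $\sV\coloneqq\varpi_*\Theta^{p-1}$. This sheaf is homogeneous, hence locally free, and $F_*\sV=\varpi_*F_*\Theta^{p-1}$ is free and nonzero. Conversely, a smooth projective toric variety with $\Nef(X)=\Eff(X)$ is a product of projective spaces \cite{FS}. So a projective toric variety carries such a $\sV$ if and only if it is homogeneous; compare \cite[Theorem C]{CRO}.
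\end{remark}

\section{On the Lifts to Characteristic Zero}\label{sec.Lifts}

\subsection{Equivariant lifts}
Let $W$ be the ring of Witt vectors of $k$. By a \emph{lift} of $X$, we mean the geometric generic fiber $X_0$ of a smooth projective $W$-scheme $\cX$ with closed fiber $X$.

\begin{lemma}\label{lem.Lift}
Let $X$ be an $F$-split Fano variety.
\begin{enumerate}
\item For every torus $T\subset\Aut(X)$, there is a lift of $X$ on which a torus of dimension $\dim T$ acts faithfully. In particular, $X$ has a lift.
\item Every lift $X_0$ is Fano, specialization identifies $N^1(X_0)$ with $N^1(X)$, and $\dim\Aut(X)\geq\dim\Aut(X_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $X\subset\bP^N$ by the complete linear system of a very ample power of $\omega_X^{-1}$. By Corollary \ref{cor.Vanishing}, the groups $H^1(\sO_X(1))$, $H^2(\sO_X)$ and $H^2(\sT_X)$ vanish. The Euler and normal sequences then show that the normal bundle has no $H^1$. So the Hilbert scheme of $\bP^N_W$ is smooth over $W$ at $[X]$.

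In suitable coordinates, $T$ is a diagonal subtorus of $\mathrm{PGL}_{N+1}$. It is thus the reduction of a diagonal subtorus $\mathbb{T}$ over $W$. The fixed scheme of a torus acting on a smooth $W$-scheme is smooth \cite[Proposition A.8.10]{CGP}. By Hensel's lemma, $X$ lifts to a $\mathbb{T}$-invariant flat subscheme $\cX\subset\bP^N_W$, which is smooth over $W$. Its geometric generic fiber is irreducible and spans $\bP^N$, so $\mathbb{T}$ acts faithfully on it. This proves (a).

For (b), ampleness is an open condition. Specialization preserves intersection numbers \cite[\S20.3]{Fulton} and induces an injection $N^1(X_0)\to N^1(X)$. This map is onto because invertible sheaves lift, as $H^2(\sO_X)=0$. Finally, $\Aut(\cX/W)$ is of finite type over $W$, and its fiber dimension is upper semicontinuous along the identity section.
\end{proof}

\subsection{Extremal rays and the Hilbert polynomial}
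The Riemann--Roch polynomial of a $\bP^1$-fibration vanishes on the classes of degree $-1$ on the fibers. This fact is also the starting point of \cite{OSWW}. We transfer it from a universal family of rational curves to the ambient variety.

\begin{proposition}\label{prop.CharZero}
Let $Y$ be a $d$-dimensional Fano variety in characteristic zero and set $\vartheta=-K_Y/2$. Suppose that $\ch_2(\sT_Y)$ is numerically trivial and that \eqref{eq.Hilbert} holds on $Y$. Let $\cH$ be an unsplit family of rational curves that contains a free curve and whose non-free members form a subset of codimension at least $2$. Then $\ev\colon\cU\to Y$ is an isomorphism. In particular, $Y\to\cH$ is a smooth $\bP^1$-fibration.
\end{proposition}

\begin{proof}
Let $\delta$ be the degree of the curves in $\cH$, and let $\cU^\circ\subset\cU$ be the union of the free ones. The complement of $\cU^\circ$ has codimension at least $2$, and $\ev$ is smooth on $\cU^\circ$ by \ref{R1}. In particular, $\ev$ is surjective.

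\begin{claim}
The fibers of $\ev$ are connected.
\end{claim}

\begin{proof}[Proof of claim]
Let $\cU\to Y'\xrightarrow{\nu}Y$ be the Stein factorization and let $D\subset Y'$ be a prime divisor. Since $Y'$ is normal, $D$ is Cartier at its generic point. So it is dominated by a prime divisor $\tilde D\subset\cU$, which must meet $\cU^\circ$. By smoothness, a local equation of $\nu(D)$ vanishes to order exactly $1$ along $\tilde D$, hence also along $D$. Thus $\nu$ is unramified in codimension $1$, and it is \'etale by purity of the branch locus. Fano varieties in characteristic zero are simply connected, so $\nu$ is an isomorphism.
\end{proof}

Let $S$ be a general fiber of $\ev$. By Theorem \ref{thm.AC} and the hypothesis on $\ch_2$, we have $-K_S\equiv\frac{\delta-2}{2}\lambda$ with $\lambda$ ample. So $S$ is either a point or a Fano variety. In both cases, $H^i(S,\sO_S)=0$ for $i>0$.

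Let $\tilde\cH\to\cH$ be a projective resolution that is an isomorphism over the smooth locus. Let $\pi\colon\tilde\cU\to\tilde\cH$ be the induced $\bP^1$-fibration, with evaluation map $g\colon\tilde\cU\to Y$. By \ref{R4}, a general fiber of $g$ is still $S$. Theorem \ref{thm.Kollar} gives $Rg_*\sO_{\tilde\cU}=\sO_Y$. Hence
\begin{equation}\label{eq.Transfer}
\int_{\tilde\cU}\exp(g^*D)\td(\tilde\cU)=\chi(Y,\sO_Y(D))=(D+\vartheta)^d/d!
\end{equation}
for every divisor $D$ on $Y$. The two outer terms are polynomial in $D$, so they also agree for $\bQ$-divisors.

Take $D\coloneqq K_Y/\delta=-2\vartheta/\delta$, which has degree $-1$ on the fibers of $\pi$. Let $\ell\coloneqq c_1(\sT_\pi)$. Then $g^*D+\ell/2=\pi^*\eta$ for a $\bQ$-divisor class $\eta$ on $\tilde\cH$. Therefore,
\[
\exp(g^*D)\td(\tilde\cU)=\pi^*\big(\exp(\eta)\td(\tilde\cH)\big)\cdot\frac{\ell/2}{\sinh(\ell/2)} .
\]
The last factor is an even power series in $\ell$. However, $\pi_*\ell^{2j}=0$ for all $j\geq0$. Indeed, $R\pi_*\sO_{\tilde\cU}=\sO_{\tilde\cH}$ gives $\pi_*\td(\sT_\pi)=1$, and every even power of $\ell$ occurs in $\td(\sT_\pi)$ with a nonzero coefficient. So the left-hand side of \eqref{eq.Transfer} vanishes, and we obtain
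\[
(1-2/\delta)^d\,\vartheta^d=0 .
\]
Since $\vartheta$ is ample, $\delta=2$.

It follows that $S$ is a reduced point, so $\ev$ is birational. It is \'etale on $\cU^\circ$, so its exceptional locus has codimension at least $2$. The exceptional locus of a projective birational morphism from a normal variety to a smooth one has pure codimension $1$. Hence it is empty.
\end{proof}

\begin{proposition}\label{prop.LiftIsFlag}
Suppose that $F_*\sM$ is free for an invertible sheaf $\sM$ on $X$. Then every lift $X_0$ of $X$ is a complete flag variety.
\end{proposition}

\begin{proof}
We identify the numerical classes on $X_0$ and $X$ by Lemma \ref{lem.Lift}. By Proposition \ref{prop.Basic} and specialization, $\ch_2(\sT_{X_0})$ is numerically trivial and \eqref{eq.Hilbert} holds on $X_0$.

Let $R$ be an extremal ray of $\NE(X)$. By \ref{R5}, it contains a rational curve. Choose one of minimal degree $\delta$ and let $\beta$ be its class. By Corollary \ref{cor.FreeCurves}, $\beta$ is the class of a free map, and by \ref{R2} this map lifts to a free map $f_0\colon\bP^1\to X_0$. As $R$ is arbitrary, $\NE(X)\subset\NE(X_0)$. The opposite inclusion holds by specialization, so the two cones are equal.

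Let $\Gamma$ be an effective $1$-cycle of class $\beta$ on $X_0$ with rational components. Its specialization has rational components, all of which lie in $R$ and so have degree at least $\delta$. Hence the specialization is a single reduced curve, and so is $\Gamma$. In particular, $f_0$ is birational onto its image and belongs to an unsplit family $\cH$, which has dimension $\delta+d-3$.

\begin{claim}
Every irreducible component $N_0$ of the locus of non-free maps $\bP^1\to X_0$ of class $\beta$ has dimension at most $\delta+d-2$.
\end{claim}

\begin{proof}[Proof of claim]
Pick a map in $N_0$. After replacing $W$ by a finite extension $W'$, we may assume that $N_0$ is defined over the fraction field and that the map extends to a stable map of genus $0$ over $W'$. By the previous paragraph, the closed fiber has exactly one non-contracted component. By stability, it has no other component. So, after reparametrization, our map extends to $\bP^1_{W'}\to\cX_{W'}$.

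Since $N_0$ is invariant under $\Aut(\bP^1)$, its closure in $\Hom_{W'}(\bP^1,\cX_{W'})$ meets the closed fiber. This closure is flat over $W'$, so its closed fiber has dimension $\dim N_0$. By \ref{R2}, that fiber consists of non-free maps. The claim now follows from Corollary \ref{cor.FreeCurves}(a).
\end{proof}

Dividing by $\Aut(\bP^1)$, we see that the non-free members of $\cH$ have codimension at least $2$. By Proposition \ref{prop.CharZero}, $X_0\to\cH$ is a smooth $\bP^1$-fibration with fibers of class $\beta$. It is the contraction of $R$. This applies to every extremal ray, so we conclude by Theorem \ref{thm.OSWW}.
\end{proof}

Combining Proposition \ref{prop.LiftIsFlag} with Lemma \ref{lem.Lift} and Theorem \ref{thm.OSWW}, we obtain the following.

\begin{corollary}\label{cor.Aut}
With notation as in Proposition \ref{prop.LiftIsFlag}, $\dim\Aut(X)\geq2d+\rho(X)$, and every torus in $\Aut(X)$ has dimension at most $\rho(X)$.
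\end{corollary}

\section{Opposite Points and Homogeneity}\label{sec.Homogeneity}

It remains to show that $X$ is not a non-homogeneous degeneration of its lifts, nor a homogeneous space with non-reduced stabilizers. We assume for now that $F_*\sM$ is free for an invertible sheaf $\sM$.

\subsection{Opposite points}
Let $\tau\colon F_*\omega_X^{1-p}\to\sO_X$ be the Frobenius trace and set $\sM'\coloneqq\omega_X^{1-p}\otimes\sM^{-1}$. By duality for $F$, multiplication followed by $\tau$ identifies $F_*\sM'$ with $(F_*\sM)^\vee$ \cite[\S1.3]{BK}. So $F_*\sM'$ is free as well. Writing $V\coloneqq H^0(X,\sM)$ and $V'\coloneqq H^0(X,\sM')$, we get a perfect $k$-bilinear pairing
\[
V\times V'\to k,\qquad\langle s,s'\rangle\coloneqq\tau(ss')^p .
\]
On $G/B$, this is the pairing of Steinberg modules from which Frobenius splittings are usually built; see \cite[\S2.3]{BK}.

For $x,y\in X$, let $V_x\subset V$ and $V'_y\subset V'$ be the hyperplanes of sections vanishing at $x$ and at $y$, respectively. Let $s'_x\in V'$ span the annihilator of $V_x$, and let $s_y\in V$ span the annihilator of $V'_y$.

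\begin{definition}
We say that $x$ is \emph{opposite} to $y$ if $\langle s_y,s'_x\rangle\neq0$.
\end{definition}

Equivalently, $s_y$ does not vanish at $x$. In particular, every $y\in X$ has an opposite point.

\begin{lemma}\label{lem.NoNilpotents}
Let $x$ be opposite to $y$. Let $\xi\in H^0(X,\sT_X)$ vanish at $x$ and $y$ and satisfy $\xi^p=0$. Then $\xi=0$.
\end{lemma}

\begin{proof}
Let $L_\xi$ denote the Lie derivative. We first observe that
\begin{equation}\label{eq.Lie}
\tau\circ L_\xi=0\quad\text{on }\omega_X^{1-p}.
\end{equation}
Indeed, let $\eta$ be a local generator of $\omega_X$ and let $\kappa$ be the Cartier operator. For a local section $\alpha$ of $\omega_X$, we have $\tau(\alpha\otimes\eta^{-p})=\kappa(\alpha)/\eta$ and $L_\xi(\alpha\otimes\eta^{-p})=L_\xi\alpha\otimes\eta^{-p}$. The form $L_\xi\alpha=d(\iota_\xi\alpha)$ is exact, so $\kappa$ kills it.

Since $H^1(X,\sO_X)=0$, there is a $k$-linear map $\nabla\colon\sM\to\sM$ with $\nabla(as)=\xi(a)s+a\nabla s$. Let $\nabla'$ be the operator of the same kind on $\sM'$ that is determined by
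\[
L_\xi(ss')=(\nabla s)s'+s(\nabla's').
\]
By \eqref{eq.Lie}, $\langle\nabla s,s'\rangle=-\langle s,\nabla's'\rangle$. As $\xi$ vanishes at $x$, the operator $\nabla$ preserves $V_x$. Hence $s'_x$ is an eigenvector of $\nabla'$. In the same way, $s_y$ is an eigenvector of $\nabla$.

Thus $\sigma\coloneqq s_ys'_x$ satisfies $L_\xi\sigma=c\sigma$ for some $c\in k$. Since $\tau(\sigma)\neq0$, \eqref{eq.Lie} forces $c=0$. For every rational function $b$, we then have
\begin{equation}\label{eq.Image}
\tau\big(\xi(b)\sigma\big)=\tau\big(L_\xi(b\sigma)\big)=0 .
\end{equation}

Suppose that $\xi\neq0$. As $\xi^p=0$, there is a rational function $a$ with $\xi(a)\neq0$ and $\xi^2(a)=0$. Then $b\coloneqq a/\xi(a)$ satisfies $\xi(b)=1$. So \eqref{eq.Image} gives $\tau(\sigma)=0$, which is absurd.
\end{proof}

\subsection{Main Theorem}

\begin{theorem}[Main Theorem]\label{thm.Main}
Let $X$ be a proper variety, $\sL$ an invertible sheaf on $X$, and $e>0$. Then $F^e_*\sL$ is free if and only if $X$ is a complete flag variety and $\sL\simeq\Theta^{q-1}$.
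\end{theorem}

\begin{proof}
The ``if'' part is the Andersen--Haboush theorem. Conversely, suppose that $F^e_*\sL$ is free. By Lemma \ref{lem.FirstFrobenius}, we are in the setting of this section.

Write $\rho\coloneqq\rho(X)$ and let $G$ be the reduced identity component of $\Aut(X)$. Since $X$ is Fano, $G$ is a smooth connected affine group. Its Lie algebra is a restricted Lie subalgebra of $H^0(X,\sT_X)$. By Corollary \ref{cor.Aut}, $\dim G\geq2d+\rho$ and the tori in $G$ have dimension at most $\rho$.

Let $x$ be opposite to $y$, and let $T\subset G$ be the reduced identity component of the stabilizer of $(x,y)$. A subgroup $\bG_{\mathrm{a}}\subset T$ would give a nonzero vector field $\xi$ with $\xi^p=0$ that vanishes at $x$ and $y$. By Lemma \ref{lem.NoNilpotents}, there is no such subgroup. Hence $T$ is a torus, and
\[
2d\geq\dim G\cdot(x,y)=\dim G-\dim T\geq(2d+\rho)-\rho .
\]
So equality holds throughout. That is, the orbit of $(x,y)$ is open in $X\times X$, we have $\dim G=2d+\rho$, and $T$ is a maximal torus of dimension $\rho$.

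In particular, the orbit $G\cdot y$ is open in $X$. Every point $y$ has an opposite point, so all orbits are open and $G$ acts transitively on $X$. The radical of $G$ fixes a point by Borel's theorem. Being normal, it fixes every point, so it is trivial. Thus $G$ is semisimple of rank $\rho$, with $d$ positive roots.

Next, consider the evaluation map
\[
\Lie G\to T_xX\oplus T_yX .
\]
Its kernel is $T$-invariant and contains $\Lie T$, so it is the sum of $\Lie T$ and some root spaces. Root vectors satisfy $\xi^p=0$. By Lemma \ref{lem.NoNilpotents}, no root space occurs. The kernel is therefore $\Lie T$, and the map is surjective by counting dimensions.

It follows that the orbit map $G\to X$ at $x$ is smooth. Hence $X\simeq G/P$ for a \emph{reduced} parabolic subgroup $P$. Since $\dim G/P=d$ is the number of positive roots, $P$ is a Borel subgroup.

Finally, $c_1(\sL)=(q-1)\vartheta$ by Proposition \ref{prop.Basic}. The Picard group of $G/B$ is torsion-free, so $\sL\simeq\Theta^{q-1}$.
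\end{proof}

\begin{corollary}\label{cor.Jets}
Let $X$ be smooth and projective, and let $\sL=\sO_X(L)$ separate $q$-Frobenius jets at a point $x$. Then $2L+(q-1)K_X$ is $\bQ$-linearly equivalent to an effective $\bQ$-divisor. It is numerically trivial if and only if $X$ is a complete flag variety and $\sL\simeq\Theta^{q-1}$.
\end{corollary}

\begin{proof}
Choose $q^d$ sections of $\sL$ that form a basis of $\sL/\fm_x^{[q]}\sL$. They define a map $\sO_X^{\oplus q^d}\to F^e_*\sL$ that is an isomorphism at $x$. Its determinant vanishes along an effective divisor $E$. By \eqref{eq.c1},
\[
2E\sim_{\bQ}q^{d-1}\big(2L+(q-1)K_X\big).
\]
If this class is numerically trivial, then $E=0$. So $F^e_*\sL$ is free and Theorem \ref{thm.Main} applies. The converse is clear.
\end{proof}

\subsection{Further problems}
We have used that $\sV$ has rank $1$ to compute the Todd class and to define opposite points. In higher rank, we only know Theorem C. By Remark \ref{rem.Homogeneous}, the answer to the first question below is affirmative for toric varieties.

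\begin{question}
Let $X$ be a projective variety with a locally free sheaf $\sV\neq0$ such that $F_*\sV$ is free. Is $X$ a rational homogeneous space?
\end{question}

\begin{question}
Let $\sL$ be an invertible sheaf on a smooth projective variety $X$ such that $F_*\sL$ is numerically flat. Is $X$ a bundle of complete flag varieties over a variety with numerically flat tangent sheaf?
\end{question}

\end{document}
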